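\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[text={6.5in,9in},centering,letterpaper]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand\F{\mathbb F_2}
\newcommand\T{\mathcal T}
\newcommand\bL{\mathbb L}
\newcommand\x{\mathbf x}
\newcommand\y{\mathbf y}
\newcommand\ba{\mathbf a}
\newcommand\bb{\mathbf b}
\newcommand\St{\mathbf S}
\newcommand\as{\boldsymbol\alpha}
\newcommand\bs{\boldsymbol\beta}
\newcommand\gs{\boldsymbol\gamma}
\newcommand\wt{\mathrm{wt}}
\newcommand\Rect{\mathrm{Rect}^\circ}
\newcommand\CFL{\mathit{CFL}}
\newcommand\CFK{\mathit{CFK}}
\newcommand\Id{\mathrm{Id}}
\newcommand{\step}[2]{\subsection*{Step #1: #2}}

\begin{document}

\title{On combinatorial cobordism maps and conjugation in link Floer homology}
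\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Grid diagrams give a combinatorial description of the link Floer complex. We show that they also describe its maps. Each elementary move on grid diagrams comes with an explicit count of polygons over $\F[U,V]$. We prove that this count is the link cobordism map defined by holomorphic curves, and that every decorated cobordism in $[0,1]\times S^3$ is a composite of such moves. As a consequence, we obtain a combinatorial description of the Hendricks--Manolescu involution of every knot in $S^3$.
\end{abstract}

\maketitle

\section{Introduction}

Knot Floer homology \cite{OSknots,Ras} and its extension to links \cite{OSlinks} are defined by counting holomorphic disks. For links in $S^3$, a grid diagram turns the differential into a count of rectangles \cite{MOS}. Manolescu, Ozsv\'ath, Szab\'o and Thurston \cite{MOST} proved by elementary means that the homotopy type of this combinatorial complex is a link invariant.

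The holomorphic theory has since acquired much more structure than a homotopy type. It is natural under diffeomorphisms \cite{JTZ}. Decorated surfaces induce maps on it, constructed by Juh\'asz \cite{Ju} for the hat version and by Zemke \cite{Z1} for the full complex. Conjugation of Heegaard diagrams gives the map $\iota_K$ of Hendricks and Manolescu \cite{HM}. Many four-dimensional applications rest on these maps, whose definitions involve holomorphic triangles along sequences of Heegaard moves.

The aim of this paper is to describe all of these maps, for links in $S^3$, in terms of grid diagrams. We begin by recalling the complex.

A \emph{grid diagram} $G$ of size $n$ consists of $n$ horizontal circles $\as$ and $n$ vertical circles $\bs$ on a torus $\T$, with one marking $O$ and one marking $X$ in each row and in each column. We allow an $O$ and an $X$ to share a square, and we always assume $n\geq 3$. A \emph{state} is a set of $n$ intersection points, one on each circle; the set of states is $\St(G)$. A rectangle from $\x$ to $\y$ has its lower left and upper right corners in $\x$ and its other corners in $\y$, the two states agreeing elsewhere. Let $\Rect(\x,\y)$ be the set of those which are \emph{empty}, that is, whose interior misses $\x$. For a two-chain $p$ in $\T$, let $O(p)$ and $X(p)$ be its total multiplicities at the $O$'s and at the $X$'s, and put
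\[
\wt(p)=U^{O(p)}V^{X(p)}.
\]
The complex $C(G)$ is the free module over $R=\F[U,V]$ generated by $\St(G)$, with
\[
\partial \x=\sum_{\y}\ \sum_{r\in\Rect(\x,\y)}\wt(r)\cdot \y .
\]

The diagram $G$ is a Heegaard diagram for a \emph{based link} $\bL_G$: an oriented link $L_G$ with basepoints of two types, $w$ (the $O$'s) and $z$ (the $X$'s), which alternate along each component. By \cite{MOS}, $C(G)$ is the link Floer complex $\CFL(\bL_G)$ computed from this diagram, with the variable $U$ for every $w$ and the variable $V$ for every $z$.

A \emph{decorated cobordism} $\mathcal F=(\Sigma,A)$ between based links is an oriented cobordism $\Sigma\subset[0,1]\times S^3$, together with a properly embedded one-manifold $A$ which meets every component of $\Sigma$ and divides it into two subsurfaces $\Sigma_w$ and $\Sigma_z$. Each arc of $\partial\Sigma\setminus A$ must contain exactly one basepoint, of the corresponding type. Zemke associates to $\mathcal F$ a chain map $F_{\mathcal F}$, well defined up to chain homotopy.

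In Section~\ref{sec:maps} we list six kinds of moves on grid diagrams: shifts, cuts, commutations, saddles, births and deaths. Each has a decorated cobordism and an explicit chain map, which counts triangles, rectangles, pentagons, or the domains used for stabilization in \cite{MOST}. A \emph{grid movie} $m$ is a finite sequence of these moves. Composing, we get a decorated cobordism $\mathcal F_m$ and a combinatorial chain map $f_m$. Our main result is the following.

\begin{theorem}\label{thm:main}
Let $G_0$ and $G_1$ be grid diagrams.
\begin{enumerate}
\item For every grid movie $m$ from $G_0$ to $G_1$, the map $f_m\colon C(G_0)\to C(G_1)$ is chain homotopic over $R$ to the link cobordism map $F_{\mathcal F_m}$.
\item Every decorated cobordism from $\bL_{G_0}$ to $\bL_{G_1}$ is isotopic, relative to its boundary, to $\mathcal F_m$ for some grid movie $m$.
\end{enumerate}
In particular, the chain homotopy class of $f_m$ depends only on the isotopy class of $\mathcal F_m$.
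\end{theorem}

The proof of (2) is constructive: it converts a movie of planar link diagrams into a grid movie. Thus the maps induced by concordances, and the action of the symmetries of a based link on its full complex, can be read off from grid diagrams.

Let $G^*$ be obtained by reflecting $G$ in the diagonal and exchanging the $O$'s with the $X$'s. Reflecting states and exchanging $U$ with $V$ gives an isomorphism $t\colon C(G)\to C(G^*)$. Suppose that $G$ represents a knot $K$, and label the markings $O_1,X_1,\dots,O_n,X_n$ in their order along $K$. Let $\Phi_i$ and $\Psi_i$ be the maps which count empty rectangles through $O_i$ and $X_i$; see Equation~\eqref{eq:cut}. Write $\CFK(K)$ for the knot Floer complex over $R$, with one basepoint of each type.

\begin{theorem}\label{thm:iota}
There is an algorithm which produces from $G$ a grid movie $m$ from $G^*$ to $G$ with the following property. The map $e=\Phi_2\cdots\Phi_n\Psi_2\cdots\Psi_n$ is idempotent up to homotopy, and the summand of $C(G)$ which it splits off, equipped with the map induced by $f_m\circ t$, is homotopy equivalent to $(\CFK(K),\iota_K)$.
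\end{theorem}

Consequently the involutive knot Floer complex of every knot in $S^3$ is combinatorially computable. So are the concordance invariants $\underline V_0$ and $\overline V_0$ of \cite{HM} and, by the surgery formula of \cite{HHSZ}, the involutive Floer homology of surgeries on $K$.

Several of the formulas used here are not new. The maps for commutations and deaths come from \cite{MOST}. Grid maps for saddles, births and deaths were introduced by Sarkar \cite{Sa}; see also \cite{OSS,BLW}. Presentations of surfaces by sequences of grid diagrams were studied by Graham \cite{Gr}, and Section~\ref{sec:movies} refines Cromwell's theorem \cite{Cr} by keeping track of isotopies and decorations. In other directions, Juh\'asz and Marengon \cite{JM} computed the hat maps of elementary link cobordisms, and \cite{LMW,MOT} describe the maps of four-manifolds combinatorially. Bordered methods compute the involution on $\widehat{\mathit{HF}}$ \cite{HL} and give information on a truncation of $\iota_K$ \cite{Ka}, and symmetric grid diagrams of strongly invertible knots are treated in \cite{Fr}. To our knowledge, neither the identification in Theorem~\ref{thm:main} nor a combinatorial description of $\iota_K$ for arbitrary knots was previously available.

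The proof counts no holomorphic curves beyond bigons, small triangles and rectangles. Its main tool is that grid complexes are rigid: a chain map $C(G)\to C(G)$ of degree zero which is supported on nonnegative domains is either zero or the identity. The idea of using positivity of domains to pin down holomorphic counts on a grid goes back to Manolescu, Ozsv\'ath and Thurston \cite{MOT}, who also related the stabilization domains of \cite{MOST} to holomorphic triangles.

These results fall short of a fully elementary theory in two respects. The invariance of $f_m$ is deduced from the holomorphic theory, rather than proved directly. Also, we work only with coefficients modulo two.

The paper is organized as follows. The moves and their maps are defined in Section~\ref{sec:maps}, where rigidity is also proved. Parts (1) and (2) of Theorem~\ref{thm:main} are proved in Sections~\ref{sec:identify} and~\ref{sec:movies}. Theorem~\ref{thm:iota} is proved in Section~\ref{sec:iota}.

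\section{Maps on the chain complex $C(G)$}\label{sec:maps}

\subsection{Terminology}

A \emph{domain} from $\x$ to $\y$ is a combination $p$ of squares such that the horizontal part of $\partial p$ has boundary $\y-\x$. Let $P_\x(p)$ be the sum, over the points of $\x$, of the average multiplicity of $p$ in the four adjacent squares, and let $\mu(p)=P_\x(p)+P_\y(p)$. The complex $C(G)$ has two gradings. The first, $M_O$, is the Maslov grading of \cite{MOS,MOST}, and the second, $M_X$, is defined in the same way using the $X$'s. The variables $U$ and $V$ have bidegrees $(-2,0)$ and $(0,-2)$. By \cite{MOS},
\begin{equation}\label{eq:maslov}
M_O(\x)-M_O(\y)=\mu(p)-2\,O(p),\qquad M_X(\x)-M_X(\y)=\mu(p)-2\,X(p).
\end{equation}
If we set $V=1$, the homology of $C(G)$ becomes a free $\F[U]$-module of rank $2^{n-1}$. The same holds with $U$ and $V$ exchanged.

We regard $\T$ as the Heegaard torus of a splitting $S^3=H_\alpha\cup H_\beta$. Meridian disks bounded by the circles cut $H_\alpha$ into one ball for each row, and $H_\beta$ into one ball for each column. The link $L_G$ consists of an unknotted arc in each ball, joining its two markings. In a planar picture $H_\beta$ lies above the plane, so that vertical segments pass over horizontal ones. The following standard fact shows that the choice of arcs is immaterial, even when we keep track of isotopies.

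\begin{lemma}\label{lem:tangle}
Two isotopies of a trivial tangle in a three-ball, fixed on the boundary and with the same initial and final positions, are homotopic.
\end{lemma}

\begin{proof}
By \cite{Ha}, the fundamental group of the space of such tangles is the mapping class group of the pair relative to the boundary sphere. A diffeomorphism of the pair can be isotoped to fix disks separating the strands, and then a bridge disk for each strand. The complement of these disks is a union of balls, so the diffeomorphism is isotopic to the identity.
\end{proof}

\subsection{Shifts and cuts}

A \emph{shift} is an isotopy through grid diagrams, for example a cyclic permutation. Its cobordism is the trace of the resulting isotopy of based links, and its map is the tautological identification of states.

A \emph{cut} at $O_i$ leaves $G$ unchanged. Its cobordism is the product, with the strip of $\Sigma_w$ through $O_i$ cut into two pieces. Its map is
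\begin{equation}\label{eq:cut}
\Phi_i(\x)=U^{-1}\sum_{\y}\ \sum_{r\in\Rect(\x,\y),\ O_i\in r}\wt(r)\cdot\y .
\end{equation}
A cut at $X_i$ and its map $\Psi_i$ are defined symmetrically.

\subsection{Commutations and saddles}\label{sub:saddle}

Place the markings at distinct heights. Let $\gamma_1$ be a circle in the two columns adjacent to a vertical circle $\beta_1$, which is transverse to the horizontal direction and crosses $\beta_1$ at two points, neither on a horizontal circle. Going upwards, $\gamma_1$ crosses $\beta_1$ from right to left at a point $a_1$, and from left to right at a point $b_1$. The two circles bound two bigons $B_1$ and $B_1'$. We consider three cases:
\begin{itemize}
\item in a \emph{commutation}, each bigon contains one $O$ and one $X$;
\item in an \emph{$X$-saddle}, each bigon contains one $X$ and no $O$;
\item in an \emph{$O$-saddle}, each bigon contains one $O$ and no $X$.
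\end{itemize}
In each case, replacing $\beta_1$ by $\gamma_1$ and straightening by a horizontal isotopy gives a grid diagram $G'$. For $\x\in\St(G)$, let $\x'\in\St(G')$ be obtained by sliding the point on $\beta_1$ horizontally to $\gamma_1$.

Let $\Delta(\x)$ be the triangle inside $B_1$ or $B'_1$ whose corners are $a_1$, $\x\cap\beta_1$ and $\x'\cap\gamma_1$. Suppose that the boundary of $r\in\Rect(\x,\y)$ passes through $b_1$. Then we form a pentagon $p(r)$ by letting this side of $r$ follow $\beta_1$ from the point of $\x$ to $b_1$, and then $\gamma_1$ to the point of $\y'$. Define maps from $C(G)$ to $C(G')$ by
\[
N(\x)=\wt(\Delta(\x))\cdot \x',\qquad
P(\x)=\sum_{\y}\ \sum_{r\in\Rect(\x,\y),\ b_1\in\partial r}\wt(p(r))\cdot\y' .
\]

For a commutation, the arcs of the two columns can be taken to lie over the bigons. Then $\beta_1$ and $\gamma_1$ give Heegaard diagrams of the same based link. The cobordism is the trace of the straightening isotopy, and the map is $P$. Commutations of rows are defined by reflecting in the diagonal.

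For a saddle, let $Z\subset H_\beta$ be the union of the balls of the two columns. Each of the four regions of $\partial Z\setminus(\beta_1\cup\gamma_1)$ contains one marking. Draw a circle in $\partial Z$ through the four markings, crossing each of the four arcs of $\beta_1\cup\gamma_1$ once. It bounds a disk in $Z$ containing both strands of $L_G\cap Z$, and we take a band joining the strands in this disk. Surgery on the band gives the tangle split by the disk bounded by $\gamma_1$. The cobordism is the band attachment followed by the straightening isotopy. There are two decorations. For an $X$-saddle, the map is $N$ if the band lies in $\Sigma_z$, and $P$ if it lies in $\Sigma_w$. For an $O$-saddle, $w$ and $z$ are exchanged.

When the two markings in the bigons lie in adjacent rows, and $a_1$ and $b_1$ are placed in these rows, $N$ is the saddle map of \cite{Sa}.

\subsection{Births and deaths}\label{sub:birth}

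Let $G^+$ be obtained from $G$ by adding a row and a column, with a new $O$ and a new $X$ in their common square. Then $L_{G^+}$ is the union of $L_G$ and a small unknot. The passage from $G$ to $G^+$ is a \emph{birth}, and the reverse is a \emph{death}. The cobordism is the product together with a small disk bounded by the unknot, divided by one arc.

Let $x_0$ be the lower left corner of the new square. We regard the circles $\alpha_*$ and $\beta_*$ through $x_0$ as the new ones, so that a state $\y$ of $G$ gives a state $\y\cup x_0$ of $G^+$. As in \cite[Section 3.2]{MOST}, a domain $p$ in $G^+$ from $\x$ to $\y\cup x_0$ has \emph{type $L$} if it is zero, or if it satisfies the following conditions:
\begin{itemize}
\item $p$ is nonnegative and has connected boundary;
\item at each point of $\x\cup\y$ other than $x_0$, at least three adjacent squares have multiplicity zero;
\item for some $k$, the square to the lower left of $x_0$ has multiplicity $k-1$, and the other three squares at $x_0$ have multiplicity $k$.
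\end{itemize}
Let $\wt_0(p)$ be the weight of $p$ with the two new markings ignored. The death map is
\[
D\colon C(G^+)\to C(G),\qquad D(\x)=\sum_{\y\in\St(G)}\ \sum_{\substack{p \text{ of type } L\\ \text{from }\x\text{ to }\y\cup x_0}}\wt_0(p)\cdot\y .
\]
Reflection in a vertical line reverses the direction of all rectangles, and so replaces each complex by its dual. The birth map $E\colon C(G)\to C(G^+)$ is defined to be the transpose of the death map of the reflected diagrams. Thus it counts certain nonnegative domains starting at $\x\cup x_1$, where $x_1$ is the lower right corner of the new square.

\begin{lemma}\label{lem:DE}
The maps $D$ and $E$ are chain maps, of bidegrees $(1,1)$ and $(0,0)$, and neither is null-homotopic. After setting $V=1$, there is a homotopy equivalence preserving $M_O$ from $C(G^+)$ to the sum of $C(G)$ and a copy of $C(G)$ with grading lowered by one. The same holds for $U=1$ and $M_X$.
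\end{lemma}

\begin{proof}
Consider first the complexes $C^-$ of \cite{MOST}, which have one variable for each $O$ and ignore the $X$'s. Let $U'$ be the variable of the new $O$, and $U''$ that of the $O$ in the row below it. We may reposition the $X$'s so that $G^+$ becomes a stabilization of $G$ of the kind treated in \cite[Section 3.2]{MOST}. By \cite[Lemma 3.5 and Proposition 3.8]{MOST}, there is a grading-preserving quasi-isomorphism from $C^-(G^+)$ to the mapping cone of $U''-U'$ on $C^-(G)[U']$. Its component in the source of the cone, whose grading is lowered by one, counts domains of type $L$ without the variable $U'$. The complexes are free, graded and finitely generated, so this is a homotopy equivalence. Setting all the variables equal to $U$ gives the stated equivalence for $V=1$, with $D$ as one component.

The new $X$ occupies the same square as the new $O$, so the same reasoning applies with $O$ and $X$ exchanged. It follows that $D$ has bidegree $(1,1)$. The map $\partial D+D\partial$ is homogeneous for $M_X$ and vanishes when $V=1$, so it vanishes. When $V=1$ the map $D$ is surjective on homology, so it is not null-homotopic.

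By duality, $E$ is a homogeneous chain map which is not null-homotopic. There is an unmarked empty rectangle in the new column from $\x\cup x_1$ to $\x\cup x_0$. Hence $\x\cup x_1$ has the same bigrading as $\x$, and $E$ has bidegree $(0,0)$.
\end{proof}

\subsection{Rigidity}

\begin{definition}
An $R$-linear map $f\colon C(G)\to C(G)$ is \emph{positive} if, whenever $U^aV^b\,\y$ appears in $f(\x)$, there is a nonnegative domain $p$ from $\x$ to $\y$ with $O(p)\leq a$.
\end{definition}

\begin{lemma}\label{lem:index}
A nonnegative domain $p$ has $\mu(p)\geq0$, with equality only if $p=0$.
\end{lemma}

\begin{proof}
The inequality is clear. If equality holds, then $p$ vanishes near every point of its initial and final states, so these states agree and $\partial p$ is a combination of whole circles. Each circle contains a point of the state, near which $p$ vanishes. Hence $\partial p=0$, and $p=0$.
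\end{proof}

\begin{prop}\label{prop:rigid}
Let $f$ be positive, of bidegree $(k,k)$. If $k>0$, then $f=0$. If $k=0$ and $f$ is a chain map, then $f=0$ or $f=\Id$.
\end{prop}

\begin{proof}
Suppose that $U^aV^b\,\y$ appears in $f(\x)$, and let $p$ be as in the definition. By Equation~\eqref{eq:maslov},
\[
0\leq\mu(p)\leq M_O(\x)-M_O(\y)+2a=-k.
\]
This is impossible if $k>0$. If $k=0$, then $p=0$ and $\y=\x$, and the gradings give $a=b=0$. Thus $f(\x)=\lambda(\x)\,\x$ with $\lambda(\x)\in\F$.

If $f$ is a chain map, then $\lambda(\x)=\lambda(\y)$ whenever $\y$ appears in $\partial\x$. Let $\x$ and $\y$ differ on two adjacent vertical circles only. The column between these circles splits into a rectangle from $\x$ to $\y$ and one from $\y$ to $\x$. Since $n\geq3$, we may assume that the first has height at most $n-2$. The only other rectangle from $\x$ to $\y$ then has width $n-1$ and height at least two, so it is not empty. Hence $\y$ appears in $\partial\x$. Any two states are connected by such transpositions, so $\lambda$ is constant.
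\end{proof}

\section{Comparison with the holomorphic maps}\label{sec:identify}

\subsection{The holomorphic theory}

We use the following results of Zemke. By \cite[Theorems A and B]{Z1}, the homotopy class of $F_{\mathcal F}$ is invariant under isotopy relative to the boundary, and composites of cobordisms induce composites of maps. The maps of elementary cobordisms are as follows.

\begin{enumerate}
\item[(Z1)] The complexes of any two admissible diagrams of a based link are related by a canonical homotopy equivalence, the \emph{transition map} \cite{JTZ,Z1}. For a change of almost complex structure it counts holomorphic strips. For a change of one set of attaching circles it counts holomorphic triangles in an admissible triple, with a corner at the top generator. The trace of an isotopy induces the tautological map from a diagram to its image.

\item[(Z2)] The product cobordism cut at a basepoint $w$ induces $U^{-1}$ times the count of index one disks, each weighted additionally by its multiplicity at $w$; and similarly for $z$ \cite[Section 4]{Z1}, \cite[Section 4]{Z2}.

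\item[(Z3)] Suppose that $\gamma_1$ is related to $\beta_1$ and to a band as in Section~\ref{sub:saddle}, and that the other $\gamma_i$ are small translates of the $\beta_i$. The band map counts holomorphic triangles in $(\as,\bs,\gs)$. The corner is the generator for $(\bs,\gs)$ of highest $w$-grading if the band lies in $\Sigma_z$, and that of highest $z$-grading if the band lies in $\Sigma_w$ \cite[Section 6]{Z1}.

\item[(Z4)] For a birth or death, surround the two new basepoints by small circles $\alpha_0$ and $\beta_0$, disjoint from the other circles and meeting in two points $\theta^+$ and $\theta^-$, where $\theta^+$ has the higher grading. For a suitable almost complex structure, the birth map is $\x\mapsto\x\times\theta^+$. The death map sends $\x\times\theta^-$ to $\x$, and $\x\times\theta^+$ to zero \cite[Section 7]{Z1}.
\end{enumerate}

We also recall from \cite{MOS} that the index one domains in a grid diagram with an odd count of holomorphic representatives are exactly the empty rectangles. This is independent of the markings.

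\subsection{Commutations and saddles}

We keep the notation of Section~\ref{sub:saddle}. For $i>1$, let $\gamma_i$ be a small translate of $\beta_i$, meeting it in points $a_i$ and $b_i$ and bounding unmarked bigons $B_i$ and $B_i'$. Both bigons go from $a_i$ to $b_i$. Put
\[
\ba=\{a_1,a_2,\dots,a_n\},\qquad \bb=\{b_1,a_2,\dots,a_n\}.
\]
A periodic domain of $(\as,\bs,\gs)$ is the sum of a periodic domain of $G$ and multiples of the $B_i-B_i'$. If it is nonnegative and misses the $O$'s, both parts vanish, so the triple is admissible. Let $F_\ba$ and $F_\bb$ be the weighted counts of holomorphic triangles of index zero with a corner at $\ba$ and at $\bb$.

\begin{lemma}\label{lem:triangles}
We have $F_\ba=N$ and $F_\bb=P$.
\end{lemma}

\begin{proof}
For a state $\y$, let $\psi_\y$ be the union of the $n$ triangles inside the bigons which have corners at $\y$, $\ba$ and $\y'$. It has index zero and one holomorphic representative. Any class with corners $\x$, $\ba$ and $\y'$ can be written as
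\[
\psi=p+\psi_\y+\sum_i k_i\,(B_i-B_i'),
\]
where $p$ is a domain in $G$ from $\x$ to $\y$; the index of $\psi$ is $\mu(p)$. Suppose that $\psi$ is nonnegative and has index zero. Looking outside the bigons, we see that $p$ is nonnegative, so $p=0$ by Lemma~\ref{lem:index}. Since $\psi_\y$ covers no bigon entirely, all the $k_i$ vanish. This proves that $F_\ba=N$.

For the second formula, choose a generic point in $B_1$, and modify $\wt$ by recording the multiplicity at this point with a new variable $s$. Use the modified weights in $\partial$, $N$, $P$ and $F_\bb$. We count the ends of the moduli spaces of index one triangles with a corner at $\ba$. Boundary degenerations have index at least two, and do not occur. The only nonnegative index one domains for $(\bs,\gs)$ starting at $\ba$ are the bigons, because adding a column raises the index by two. For $i>1$ the contributions of $B_i$ and $B_i'$ cancel. We obtain
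\begin{equation}\label{eq:ends}
\partial N+N\partial=\bigl(\wt(B_1)+\wt(B_1')\bigr)\,F_\bb .
\end{equation}

The left side can be computed directly. Each $r\in\Rect(\x,\y)$ corresponds to some $r'\in\Rect(\x',\y')$, and contributes the weights of $\Delta(\x)+r'$ and $r+\Delta(\y)$. We may ignore the unmarked bigons. If $\partial r$ avoids $b_1$, these two domains are equal. Otherwise they are $p(r)+B_1$ and $p(r)+B'_1$, in some order. Thus Equation~\eqref{eq:ends} also holds with $P$ in place of $F_\bb$. The polynomial $\wt(B_1)+\wt(B_1')$ is nonzero, since $s$ divides exactly one of its terms. Hence $F_\bb=P$, and we may set $s=1$.
\end{proof}

\begin{prop}\label{prop:saddle}
The maps assigned to commutations and saddles represent the corresponding link cobordism maps.
\end{prop}

\begin{proof}
The $w$-gradings of $\ba$ and $\bb$ differ by $1-2\,O(B_1)$, and their $z$-gradings by $1-2\,X(B_1)$. Replacing $a_i$ by $b_i$ for $i>1$ lowers both gradings. For a commutation of columns, $\bb$ is therefore the top generator for both gradings, and we apply (Z1) and Lemma~\ref{lem:triangles}. Rows are treated symmetrically. For an $X$-saddle, $\ba$ has the highest $w$-grading and $\bb$ has the highest $z$-grading, and we apply (Z3). The case of an $O$-saddle is symmetric.
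\end{proof}

\subsection{Births and deaths}

\begin{prop}\label{prop:birth}
The maps $E$ and $D$ represent the link cobordism maps of the birth and the death.
\end{prop}

\begin{proof}
Choose a small circle which encloses the two new markings and $x_0$, meets each of $\alpha_*$ and $\beta_*$ twice, and is disjoint from the circles of $G$. Let $\alpha_0$ and $\beta_0$ be perturbations of it which meet twice. Let $G^0$ be the Heegaard diagram obtained by adding these circles and the new markings to $G$, as in (Z4). Changing $\alpha_0$ to $\alpha_*$, and then $\beta_0$ to $\beta_*$, turns $G^0$ into $G^+$. In the two associated triples we use small translates of the unchanged circles.

Choose disjoint horizontal strips around the horizontal circles of $G$, and disjoint vertical strips around its vertical circles, avoiding the old markings. We arrange that all curves of type $\alpha$ lie in the horizontal strips, and all curves of type $\beta$ in the vertical ones. In particular, the new row and column lie in the strips. Let $c\colon\T\to\T$ collapse each strip onto its circle. For a domain $\psi$ in any of our diagrams or triples, $c_*\psi$ is a combination of squares of $G$, whose multiplicities are those of $\psi$ outside the strips.

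We first check admissibility. Let $\psi$ be a nonnegative periodic domain missing the $O$'s. Then $c_*\psi=0$, since $G$ is admissible. So $\psi$ is a combination of thin domains between translates, the new row, the new column, and the disks bounded by $\alpha_0$ and $\beta_0$. Let $k_1,\dots,k_4$ be the last four coefficients. Their sum is the multiplicity at the new $O$, which is zero. Looking far along the row and the column, and to the lower left of $x_0$, we find that $k_1$, $k_2$ and $k_3+k_4$ are nonnegative, so they vanish. The remaining domains have multiplicities of both signs unless they are zero. Hence $\psi=0$.

By (Z1), the transition maps
\[
Q\colon C(G^0)\to C(G^+),\qquad Q'\colon C(G^+)\to C(G^0)
\]
are therefore composites of maps which count holomorphic curves in these diagrams and triples, and of small isotopies supported in the strips. Every domain counted is nonnegative.

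Next we fix the gradings. Give $\x\times\theta^+$ the bigrading of $\x$, so that $\x\times\theta^-$ is lower by $(1,1)$. By (Z4) there is a short exact sequence of complexes
\[
0\longrightarrow C(G)\xrightarrow{\ i\ }C(G^0)\xrightarrow{\ \pi\ }C(G)\longrightarrow0,
\]
where $i$ and $\pi$ are the holomorphic birth and death maps. Set $V=1$. The three homology groups are free, of ranks $2^{n-1}$, $2^n$ and $2^{n-1}$, so the connecting map vanishes. Thus the highest nonzero homology of $C(G^0)$ lies in the same degree as that of $C(G)$. By Lemma~\ref{lem:DE} the same is true of $C(G^+)$. Since $Q$ and $Q'$ are homogeneous homotopy equivalences, they preserve $M_O$. Symmetrically, they preserve $M_X$.

Now consider $f^\pm(\x)=DQ(\x\times\theta^\pm)$. A term $U^aV^b\,\y$ in $f^\pm(\x)$ arises from a sequence of nonnegative domains leading from $\x\times\theta^\pm$ to $\y\cup x_0$. Let $p$ be the image of their sum under $c_*$. The map $c$ sends $\theta^\pm$ and $x_0$ to the same point, so $p$ is a nonnegative domain in $G$ from $\x$ to $\y$. The exponent $a$ is $O(p)$ plus the multiplicities of the holomorphic curves at the new $O$. Hence $f^+$ and $f^-$ are positive.

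The map $f^+$ has bidegree $(1,1)$, so it vanishes by Proposition~\ref{prop:rigid}. Thus $DQ=f^-\pi$. Since $\pi$ is surjective, $f^-$ is a chain map. It has bidegree $(0,0)$, and it is nonzero because $D$ is not null-homotopic. By Proposition~\ref{prop:rigid}, $f^-=\Id$. So $DQ=\pi$, which is the assertion for deaths.

For births, write $Q'E(\x)=g^+(\x)\times\theta^++g^-(\x)\times\theta^-$. Since $c(x_1)=c(x_0)$, the same argument shows that $g^+$ and $g^-$ are positive. The map $g^-$ has bidegree $(1,1)$ and vanishes. Then $g^+$ is a nonzero chain map of bidegree $(0,0)$, so it is the identity. Thus $Q'E=i$.
\end{proof}

\subsection{Completion of the comparison}

\begin{proof}[Proof of Theorem~\ref{thm:main}(1)]
For shifts and cuts, the assertion follows from (Z1) and (Z2). For the other moves it follows from Propositions~\ref{prop:saddle} and~\ref{prop:birth}. The composition law gives the assertion for all movies.
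\end{proof}

\section{Grid movies}\label{sec:movies}

We prove Theorem~\ref{thm:main}(2) in four steps.

\step{1}{Realize stabilizations}

A \emph{stabilization} replaces one marking by three markings in a $2\times2$ block. A stabilization at an $X$ is a birth in a diagonally adjacent square, followed by an $X$-saddle in the two columns of the block. At an $O$, we use an $O$-saddle. The band can be chosen to miss the interior of the birth disk, so the two critical points cancel. The underlying surface is then the trace of an isotopy supported in a ball which meets the link in one unknotted arc. By Lemma~\ref{lem:tangle}, this is the evident isotopy inserting a small corner. Similarly, a \emph{destabilization} is a saddle followed by a death.

Call a decoration of an annulus a \emph{rotation} if all its components are arcs joining the two ends. Call it a \emph{cup} if it has, in addition, one arc with both endpoints on the outgoing end. A \emph{cap} is the reverse of a cup. The stabilization just described is decorated by a cup.

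\begin{lemma}\label{lem:cups}
The surface of a stabilization, decorated by any cup on the stabilized component, is realized by a grid movie. The same holds for destabilizations and caps.
\end{lemma}

\begin{proof}
The extra arc of a cup surrounds one outgoing basepoint. Following the cup by a cut at an adjacent basepoint gives a cup surrounding that basepoint. Thus cuts move the extra arc around the annulus in either direction. One full circuit displaces the other arcs by two positions. Any two cups with the same based ends differ by such moves. The statement for caps follows by reversing the direction.
\end{proof}

\step{2}{Realize isotopies, ignoring the decorations}

\begin{lemma}\label{lem:isotopy}
Every isotopy from $L_{G_0}$ to $L_{G_1}$ is homotopic, with fixed ends, to a sequence of shifts, commutations, stabilizations and destabilizations. If corresponding components of $G_0$ and $G_1$ have the same number of markings, we can arrange that no component ever has fewer.
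\end{lemma}

\begin{proof}
After stabilizing we may assume that no square is doubly marked. We draw grid links as rectilinear diagrams, with vertical segments on top. Two operations are available.
\begin{itemize}
\item \emph{Sliding} a segment past a parallel one, when their projections are disjoint or nested. This is a commutation.
\item \emph{Merging} two parallel segments which are joined by a very short perpendicular one, or the reverse. The two segments may leave the short one on the same side or on opposite sides. To merge them, commute the short segment until it is next to the other end of one of them, and destabilize.
\end{itemize}

Reading a generic link diagram from left to right gives a word whose letters are crossings, left turning points and right turning points. The links with a given word form a contractible space. A \emph{rectilinear form} of the word has horizontal strands, with one vertical segment for each letter. At a crossing, the overstrand jumps across its neighbor. We also allow any number of \emph{jogs}, that is, vertical steps which cross nothing. By reversing merges, every grid diagram can be turned into a rectilinear form of a word.

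Two rectilinear forms of a word are related by our operations, through diagrams with that word. Indeed, after inserting jogs and shifting, we may assume that they have the same sequence of vertical segments. The heights of the horizontal segments are then constrained only by the order of the strands, so they range over a convex set. Along a generic path in this set, two horizontal segments become collinear only if they are disjoint or are the two sides of a jog. The first event is a slide, and the second is a merge followed by a reverse merge.

A generic isotopy changes the word by finitely many local moves; see \cite{CRS}. We realize each of them in a box, adding jogs on both sides of the box so that the heights inside can be chosen freely.
\begin{enumerate}
\item[(a)] The exchange of two distant letters is a slide of disjoint segments.
\item[(b)] The cancellation of two turning points is a merge, which leaves a jog.
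\item[(c)] In the first Reidemeister move, the two ends of a turning point cross. We merge the turning point with the jump.
\item[(d)] In the second Reidemeister move, we merge two jumps of the overstrand into a jog.
\item[(e)] To move a crossing through a turning point of the overstrand, we merge the two letters. The two sides of the move give the same result.
\item[(f)] Using (d), moving a crossing through a turning point of the understrand reduces to passing a strand over both ends of the turning point. Likewise, each third Reidemeister move reduces to one in which the top strand jumps over the other two consecutively. In both cases we merge the two jumps, and slide the resulting long segment past the remaining letter, whose segment is nested in it.
\end{enumerate}
The tangle in the box is trivial in each case. By Lemma~\ref{lem:tangle}, the isotopy we have constructed is homotopic to the given one.

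For the last assertion, keep sufficiently many additional jogs on each component, always creating new ones before removing old ones.
\end{proof}

\step{3}{Realize decorated traces of isotopies}

\begin{lemma}\label{lem:cylinder}
Theorem~\ref{thm:main}(2) holds when $\Sigma$ is the trace of an isotopy.
\end{lemma}

\begin{proof}
Isotope $A$ so that the height function is Morse on it, with all minima below all maxima and at least one maximum on each annulus. Then $A$ is a sequence of cups followed by a sequence of caps. Stabilize $G_0$ once for each cup and $G_1$ once for each cap, on the appropriate components, to obtain $G_0'$ and $G_1'$. Corresponding components of these diagrams have equally many markings. Connect $G_0'$ to $G_1'$ as in Lemma~\ref{lem:isotopy}, so that the whole sequence from $G_0$ to $G_1$ represents the given isotopy.

Between $G_0'$ and $G_1'$, the number of markings on a component never drops below its initial value. We can therefore match each destabilization with the latest unmatched stabilization on the same component. By Lemma~\ref{lem:cups}, we may choose its cap to cancel the corresponding cup. Inductively, the decoration between $G_0'$ and $G_1'$ is then a rotation on each annulus. By Lemma~\ref{lem:cups} again, the remaining cups and caps can be chosen at will. We choose them to be those of $A$, absorbing the rotation into the first cap on each annulus.
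\end{proof}

\step{4}{Realize all decorated cobordisms}

\begin{proof}[Proof of Theorem~\ref{thm:main}(2)]
Isotope $\Sigma$ so that the height function is Morse, with distinct critical values, the minima first and the maxima last. Then no level is empty. Since $A$ meets every component of $\Sigma$, it can be isotoped to contain any given finite family of disjoint arcs in the interior. We may thus assume that $A$ passes through each minimum and maximum, crosses each loop of each critical level, and misses the saddle points. Elsewhere we make it transverse to the critical levels.

Take a thin slab around each critical level. In a slab, $A$ consists of vertical arcs, together with one arc across the disk if there is a minimum or maximum. Every boundary circle of the slab meets $A$. The surface in the slab is specified by a link together with a band or a disk.

After an isotopy, each slab is the underlying surface of a grid move. For a disk, we shrink it and place it at a doubly marked square. For a band, consider an $X$-saddle between two jogs, in adjacent columns, on two adjacent and oppositely oriented strands. Its band can be taken to lie in a small box around the jogs. All oriented bands are locally equivalent, so we can move a neighborhood of the given band to this box. We then put the rest of the link in rectilinear form outside the box. By adding jogs, we ensure that every boundary circle of the slab has at least as many markings as it has points of $A$.

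Replacing a vertical arc of $A$ by a zigzag that crosses the slab three times adds two points to the circles at its ends. We can therefore make these numbers equal. The decoration in the slab is determined, up to an isotopy which may move the boundary, by these numbers and by whether the band lies in $\Sigma_w$ or in $\Sigma_z$. Both kinds of band are available as grid moves. So, after an isotopy of $A$, each slab is the decorated cobordism of a grid move. The pieces between the slabs are decorated traces of isotopies, and Lemma~\ref{lem:cylinder} applies to them.
\end{proof}

\section{Relation to involutive knot Floer homology}\label{sec:iota}

For a based link $\bL$, let $\overline\bL$ be the same oriented link with the two types of basepoints exchanged. Reversing the orientation of the Heegaard surface and exchanging $\as$ with $\bs$ turns a diagram for $\bL$ into one for $\overline\bL$. This gives a tautological isomorphism $\eta\colon\CFL(\bL)\to\CFL(\overline\bL)$, which exchanges $U$ and $V$. If $\overline{\mathcal F}$ is obtained from $\mathcal F$ by exchanging $\Sigma_w$ and $\Sigma_z$, then by \cite[Theorem 1.3]{Z2}
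\begin{equation}\label{eq:conj}
\eta\circ F_{\mathcal F}\simeq F_{\overline{\mathcal F}}\circ\eta .
\end{equation}
Let $\mathbb K$ be the knot $K$ with one basepoint of each type. By definition \cite{HM,Z2}, $\iota_K=F_{\mathcal H}\circ\eta$, where $\mathcal H$ is the cobordism from $\overline{\mathbb K}$ to $\mathbb K$ which moves the basepoints halfway around $K$.

\begin{proof}[Proof of Theorem~\ref{thm:iota}]
By (Z2), $e$ is the map of a decorated product annulus. This annulus factors as $\mathcal J\circ\mathcal Q$, where $\mathcal Q$ goes from $\bL_G$ to $\mathbb K$ and has caps around $X_2,\dots,X_n$, while $\mathcal J$ goes from $\mathbb K$ to $\bL_G$ and has cups around $O_2,\dots,O_n$. In both, we keep the dividing arc between $O_1$ and $X_1$ vertical. In the opposite composite $\mathcal Q\circ\mathcal J$ the cups and caps form a single zigzag, so this is the identity cobordism. Thus
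\[
F_{\mathcal J}F_{\mathcal Q}\simeq e,\qquad F_{\mathcal Q}F_{\mathcal J}\simeq\Id .
\]
Hence $e$ is idempotent up to homotopy, and splits off $\CFK(K)$.

Let $\rho$ be the rotation of $S^3$ which exchanges $H_\alpha$ and $H_\beta$ and reflects $\T$ in the diagonal. In the planar picture, it turns the diagram over about the diagonal. It carries the conjugate of the Heegaard diagram $G$ to $G^*$, and $\overline\bL_G$ to $\bL_{G^*}$. On generators, $\rho_*\circ\eta=t$. Let $\mathcal R$ be the trace of the isotopy which rotates $\bL_{G^*}$ back to $\overline\bL_G$. By (Z1), $\eta\simeq F_{\mathcal R}\circ t$. Together with Equation~\eqref{eq:conj}, this gives
\[
F_{\mathcal J}\,\iota_K\,F_{\mathcal Q}
\simeq F_{\mathcal J}F_{\mathcal H}F_{\overline{\mathcal Q}}\,\eta
\simeq F_{\mathcal J\circ\mathcal H\circ\overline{\mathcal Q}\circ\mathcal R}\circ t .
\]
The cobordism on the right is a decorated trace of an isotopy from $L_{G^*}$ to $L_G$. This isotopy is an explicit sequence of moves on words: a quarter turn in the plane, followed by turning the diagram over about a horizontal axis, which is done by passing a half twist through the word from left to right. The proofs of Lemmas~\ref{lem:isotopy} and~\ref{lem:cylinder} convert it into a grid movie $m$. By Theorem~\ref{thm:main}(1),
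\[
f_m\circ t\simeq F_{\mathcal J}\,\iota_K\,F_{\mathcal Q},
\]
so $f_m\circ t$ induces $\iota_K$ on the summand split off by $e$.

Finally, this summand can be found by linear algebra. Cancel generators of $C(G)$ until the differential has entries in the ideal $(U,V)$, and transfer $e$ and $f_m\circ t$ to the resulting complex. There, every null-homotopic endomorphism of degree zero is nilpotent, and this applies to $e^2+e$. Since we work in characteristic two, $e'=e^{2^k}$ is an idempotent for large $k$, and it is homotopic to $e$. The image of $e'$, with the map $e'f_mt\,e'$, is homotopy equivalent to $(\CFK(K),\iota_K)$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BLW} J.~Baldwin, T.~Lidman and C.-M.~M.~Wong, \emph{Lagrangian cobordisms and Legendrian invariants in knot Floer homology}, Michigan Math. J. \textbf{71} (2022).

\bibitem{CRS} J.~S.~Carter, J.~Rieger and M.~Saito, \emph{A combinatorial description of knotted surfaces and their isotopies}, Adv. Math. \textbf{127} (1997).

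\bibitem{Cr} P.~Cromwell, \emph{Embedding knots and links in an open book I: Basic properties}, Topology Appl. \textbf{64} (1995).

\bibitem{Fr} G.~Framba, \emph{Equivariant grid homology for strongly invertible knots}, arXiv:2607.04477.

\bibitem{Gr} M.~Graham, \emph{Grid movies}, J. Knot Theory Ramifications \textbf{23} (2014).

\bibitem{Ha} A.~Hatcher, \emph{A proof of the Smale conjecture, $\mathrm{Diff}(S^3)\simeq O(4)$}, Ann. of Math. \textbf{117} (1983).

\bibitem{HHSZ} K.~Hendricks, J.~Hom, M.~Stoffregen and I.~Zemke, \emph{Surgery exact triangles in involutive Heegaard Floer homology}, arXiv:2011.00113.

\bibitem{HL} K.~Hendricks and R.~Lipshitz, \emph{Involutive bordered Floer homology}, Trans. Amer. Math. Soc. \textbf{372} (2019).

\bibitem{HM} K.~Hendricks and C.~Manolescu, \emph{Involutive Heegaard Floer homology}, Duke Math. J. \textbf{166} (2017).

\bibitem{Ju} A.~Juh\'asz, \emph{Cobordisms of sutured manifolds and the functoriality of link Floer homology}, Adv. Math. \textbf{299} (2016).

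\bibitem{JM} A.~Juh\'asz and M.~Marengon, \emph{Computing cobordism maps in link Floer homology and the reduced Khovanov TQFT}, Selecta Math. \textbf{24} (2018).

\bibitem{JTZ} A.~Juh\'asz, D.~Thurston and I.~Zemke, \emph{Naturality and mapping class groups in Heegaard Floer homology}, Mem. Amer. Math. Soc. \textbf{273} (2021).

\bibitem{Ka} S.~Kang, \emph{Involutive knot Floer homology and bordered modules}, preprint (2022).

\bibitem{LMW} R.~Lipshitz, C.~Manolescu and J.~Wang, \emph{Combinatorial cobordism maps in hat Heegaard Floer theory}, Duke Math. J. \textbf{145} (2008).

\bibitem{MOS} C.~Manolescu, P.~Ozsv\'ath and S.~Sarkar, \emph{A combinatorial description of knot Floer homology}, Ann. of Math. \textbf{169} (2009).

\bibitem{MOST} C.~Manolescu, P.~Ozsv\'ath, Z.~Szab\'o and D.~Thurston, \emph{On combinatorial link Floer homology}, Geom. Topol. \textbf{11} (2007).

\bibitem{MOT} C.~Manolescu, P.~Ozsv\'ath and D.~Thurston, \emph{Grid diagrams and Heegaard Floer invariants}, Ann. of Math. \textbf{201} (2025).

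\bibitem{OSS} P.~Ozsv\'ath, A.~Stipsicz and Z.~Szab\'o, \emph{Grid homology for knots and links}, Math. Surveys Monogr. 208, Amer. Math. Soc., 2015.

\bibitem{OSknots} P.~Ozsv\'ath and Z.~Szab\'o, \emph{Holomorphic disks and knot invariants}, Adv. Math. \textbf{186} (2004).

\bibitem{OSlinks} P.~Ozsv\'ath and Z.~Szab\'o, \emph{Holomorphic disks, link invariants and the multi-variable Alexander polynomial}, Algebr. Geom. Topol. \textbf{8} (2008).

\bibitem{Ras} J.~Rasmussen, \emph{Floer homology and knot complements}, Ph.D. thesis, Harvard University, 2003.

\bibitem{Sa} S.~Sarkar, \emph{Grid diagrams and the Ozsv\'ath--Szab\'o tau-invariant}, Math. Res. Lett. \textbf{18} (2011).

\bibitem{Z1} I.~Zemke, \emph{Link cobordisms and functoriality in link Floer homology}, J. Topol. \textbf{12} (2019).

\bibitem{Z2} I.~Zemke, \emph{Connected sums and involutive knot Floer homology}, Proc. Lond. Math. Soc. \textbf{119} (2019).

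\end{thebibliography}

\end{document}
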